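\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\Fim}{\cF^{\mathrm{im}}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\CQ}{\bC[\![Q]\!]}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\HMF}{HMF}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
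\DeclareMathOperator{\ch}{ch}

\title{Homological mirror symmetry for the quintic 3-fold\\
without split closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, over the field of Laurent series in the K\"ahler parameter,
every bounded complex of coherent sheaves on the mirror quintic
corresponds to a single immersed Lagrangian in the quintic 3-fold,
equipped with a local system and a bounding cochain.
Neither cones nor direct summands have to be adjoined
to the Fukaya category, which we take in its relative version.
The 625 vanishing cycles and one hyperbolic 3-manifold support all objects.
The equivalence holds for Calabi-Yau hypersurfaces
in projective spaces in every dimension $n\ge3$.
\end{abstract}

\section{Introduction}

Kontsevich's homological mirror symmetry conjecture \cite{Ko}
was established for the quartic surface by Seidel \cite{SeK3},
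for the quintic 3-fold by Nohara and Ueda \cite{NU},
and for Calabi-Yau hypersurfaces in all higher projective spaces
by Sheridan \cite{ShCY}.
It has since been extended to Greene-Plesser mirrors \cite{SS},
to many Batyrev mirrors \cite{GHHPS2},
and to almost all characteristics \cite{GHHPS1,GHHPS2}.
All these theorems concern the split-closed derived Fukaya category,
which is obtained by formally adjoining cones and then direct summands.
They match a coherent sheaf with a summand of a complex of Lagrangians,
and do not say whether it comes from a Lagrangian.

Joyce \cite[Conjecture 3.6]{Jo} conjectured that the summands are superfluous
once immersed and singular Lagrangians with local systems are admitted;
see \cite{Li} for a discussion and \cite{Haug} for the 2-torus.
By a theorem of Thomason \cite{Th},
this is a question about Grothendieck groups.
For an $n$-dimensional Calabi-Yau hypersurface,
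we reduce it to the large volume limit and show there that
\begin{itemize}
\item the classes missed by the vanishing cycles are measured
by the algebraic K-group $K_n(\bC)$, and
\item every element of $K_n(\bC)$ is realized
by local systems on Lagrangians.
\end{itemize}
This leads to the following:

\begin{theorem}\label{th:main}
Let $X\subset\bP^{n+1}_\bC$ be a smooth Calabi-Yau hypersurface
of dimension $n\ge3$.
Then there is a power series $\psi\in Q\cdot\CQ^\times$ and an equivalence
\[
 H^0\Fim(X)\cong D^b\coh Z_\psi
\]
of triangulated categories over $\bK=\bC(\!(Q)\!)$.

Assume further that $n=3$, and let $N$ be any connected closed hyperbolic
3-manifold which embeds smoothly in $\bR^4$.
Then there is a Lagrangian immersion $N\to X$ such that every object
is isomorphic to one supported on $N$ and the $625$ vanishing cycles.
\end{theorem}

Here $\Fim(X)$ comes from the relative Fukaya category
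\cite{SeICM,ShCY,PS} of the Fermat hypersurface
and its toric boundary $D$, by inverting the weight $Q$ of a line.
An object is a closed graded Lagrangian immersion into $X\setminus D$,
each component of which lifts to an exact embedding in the universal cover,
together with a local system of finite rank and a bounding cochain.
The precise definition is in Section \ref{sc:fuk}.
Manifolds $N$ as in the theorem exist by \cite{Ru}.
With $m=n+2$, the mirror $Z_\psi$ is the quotient stack of the hypersurface
\[
 \{y_1\cdots y_m+\psi\,y_1^m+y_2^m+\dots+y_m^m=0\}\subset\bP^{n+1}_\bK
\]
by the group
$\Gamma=\{[\operatorname{diag}(t_1,\dots,t_m)]\mid
t_1^m=\dots=t_m^m=t_1\cdots t_m=1\}$.
After adjoining $q=\psi^{1/m}$ and rescaling $y_1$,
it becomes the mirror family of \cite{NU}.
Extension of scalars followed by split closure therefore gives back
the theorems of \cite{NU,ShCY} for the relative Fukaya category.

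The proof goes as follows:
\begin{enumerate}
\item The mirror family has a model with smooth total space
over a base with one coordinate for each component of $D$.
Every object on $Z_\psi$ extends to this model, equivariantly for a torus.
\item The equivariant Grothendieck group of the central fiber
has a homomorphism $\partial$ to $K_n(\bC)$,
whose kernel is spanned by the vanishing cycles.
\item Every closed hypersurface in $\bR^{n+1}$ is an exact Lagrangian
in the universal cover of $X\setminus D$,
and flat bundles on such hypersurfaces represent all of $K_n(\bC)$.
\item The Dennis trace and the Farrell-Jones conjecture for CAT(0) groups
allow us to compute $\partial$ on these flat bundles
without counting any holomorphic disks.
\item Idempotent completeness lifts from the central fiber to the family.
\end{enumerate}

The appearance of $K_3(\bC)$ in limits of algebraic cycles
goes back to Green, Griffiths and Kerr \cite{GGK}.
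Its relation to hyperbolic Lagrangians in the quintic
was suggested by Jefferson and Walcher \cite{JW}
and pursued by Haney \cite{Ha}.
Step 3 is a variant of the representation of K-theory classes
by flat bundles on homology spheres \cite{HV},
and Step 5 adapts Fukaya's construction of bounding cochains
from cyclic elements \cite{Fu}.

Theorem \ref{th:main} falls short of Joyce's conjecture in two respects.
First, the ground field is $\bK$ and not its algebraic closure.
Over the latter, the theorem says that the direct sum of the Galois conjugates
of any object is a single brane.
We do not know whether each conjugate is one,
since the smoothness in Step 1 is lost under ramified base change.
Second, our local systems have arbitrary rank, whereas Joyce takes rank one.
At the large volume limit of the quintic,
rank one does not suffice for our class of Lagrangians
(Proposition \ref{pr:rank}).
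We also note that we make no comparison
between the relative Fukaya category and other constructions
of the Fukaya category of $X$.

Section \ref{sc:coh} treats the mirror side.
In Section \ref{sc:fuk}, we recall what we need from \cite{NU,ShP,ShCY}
and reduce Theorem \ref{th:main} to the large volume limit.
The new Lagrangians are constructed in Section \ref{sc:real},
and their classes are computed in Section \ref{sc:K}.

\section{Coherent sheaves and matrix factorizations}\label{sc:coh}

Let $e_1,\dots,e_m$ be the basis of $\bZ^m$ and $\mathbf1$ be their sum.
Consider the rings
\[
 R=\CQ[r_1,\dots,r_m]/(r_1\cdots r_m-Q),\qquad S=R[y_1,\dots,y_m],
\]
graded by $\deg y_i=e_i$ and $\deg r_i=\mathbf1-me_i$.
Both are regular Noetherian rings with a unique maximal homogeneous ideal,
and their graded pieces are finite $\CQ$-modules.
For units $\psi_1,\dots,\psi_m\in\CQ^\times$, put
\[
 w=y_1\cdots y_m+\sum_{i=1}^m\psi_ir_iy_i^m,
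 \qquad \psi=Q\psi_1\cdots\psi_m .
\]
Let $\MF(S,w)$ be the dg category of graded matrix factorizations
of finite rank.
Its homotopy category $\HMF(S,w)$ is
the graded singularity category of $S/w$.
For $a\in\bZ^m$, we write $R(a)$ for the object given by
the module $S/(y_1,\dots,y_m)$ with its grading shifted by $a$.

\begin{lemma}\label{lm:mf}
The objects $R(a)$ split-generate $\HMF(S,w)$,
and one has
\[
 \HMF(S,w)\otimes_{\CQ}\bK\cong D^b\coh Z_\psi .
\]
\end{lemma}

\begin{proof}
The elements $r_i'=\psi_ir_i$ form another system of coordinates on $R$,
and $\partial w/\partial r_i'=y_i^m$.
Differentiating the equation $d^2=w$ shows that $y_i^m$
acts null-homotopically on every matrix factorization.
In the singularity category, every module is thus a direct summand
of its tensor product with the Koszul complex on $y_1^m,\dots,y_m^m$.
The cohomology of this tensor product has a finite filtration
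by finitely generated graded $R$-modules,
and these have finite free resolutions over $R$.
This proves the first statement.

Morphisms between matrix factorizations commute with inverting $Q$.
Every finitely generated graded $(S/w)[Q^{-1}]$-module
is the localization of such a module over $S/w$.
Hence the left hand side is $\HMF(S[Q^{-1}],w)$.
In $S[Q^{-1}]$, the elements $r_2',\dots,r_m'$ are homogeneous units
with linearly independent degrees.
Setting them equal to $1$ identifies graded $S[Q^{-1}]$-modules
with $\bK[y_1,\dots,y_m]$-modules
graded by $\bZ^m/\langle\mathbf1-me_i\rangle_i$,
and turns $w$ into the equation of $Z_\psi$.
The last group is the character group
of the inverse image of $\Gamma$ in $\Gm^m$.
The claim now follows from Orlov's equivalence \cite[Theorem 3.11]{Or}
between graded matrix factorizations of a Calabi-Yau equation
and the derived category of the hypersurface,
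in the $\Gamma$-equivariant form used in \cite{ShCY}.
\end{proof}

The central fiber, divided by its torus, is the stack
\[
 \fY=\{y_1\cdots y_m=0\}\ \subset\
 \fP=[(\mathbb{A}^m_\bC\setminus0)/\Gm^m]=[\bP^{n+1}_\bC/T],
 \qquad T=\Gm^m/\Gm .
\]
Let $F$ denote either non-connective K-theory
or Hochschild homology $HH$ over $\bC$.
For a $\bC$-algebra $B$, we write
$F(\fY;B)=F(\Perf\fY\otimes B)$, and similarly for other stacks.

\begin{lemma}\label{lm:boundary}
There is a cofiber sequence
\[
 F(\fP;B)\to F(\fY;B)\xrightarrow{\ \partial\ }\Sigma^{-n}F(B),
\]
which is compatible with the Dennis trace $K\to HH$
and natural for dg functors between the categories $\Perf B$.
For $F=HH$ one has $\partial=\tau\otimes\mathrm{id}$
under the K\"unneth isomorphism, where
\[
 \tau:HH_{-n}(\Perf\fY)\to\bC
\]
is the map for $B=\bC$.
The map $\tau$ is non-zero on the image of
$\Hom^n(\mathcal O_\fY,\mathcal O_\fY)$.
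\end{lemma}

\begin{proof}
For a non-empty subset $J\subset\{1,\dots,m\}$ with complement $I$,
let $\fP_J$ and $\fY_J$ be the open substacks where $y_j\ne0$ for all $j\in J$.
Localizing invariants such as $F(-\otimes B)$ satisfy Zariski descent
on these quotient stacks \cite{HK}.
Hence $F(\fP;B)$ and $F(\fY;B)$ are the limits over $J$
of $F(\fP_J;B)$ and $F(\fY_J;B)$.

If $I\ne\emptyset$, then $\fP_J=[\mathbb{A}^I/\Gm^I]$,
and $\fY_J$ is defined by $\prod_{i\in I}y_i=0$.
On both stacks the line bundles $\mathcal O(a)$, $a\in\bZ^I$,
form a full exceptional collection.
By additivity, both values of $F$ are $\bigoplus_{\bZ^I}F(B)$,
and restriction is an equivalence.
If $I=\emptyset$, then $\fP_J$ is a point and $\fY_J$ is empty.
The fiber of $F(\fP;B)\to F(\fY;B)$ is therefore the limit of a diagram
whose only non-zero term is $F(B)$ at the last vertex.
This limit is $\Sigma^{-(m-1)}F(B)=\Sigma^{-(n+1)}F(B)$,
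which gives the cofiber sequence.
The compatibilities hold because the construction is natural in $F$ and $B$.

The same computation applies to $R\Gamma(-,\mathcal O)$,
which equals $\bC$ on every non-empty $\fP_J$ and $\fY_J$.
It gives a cofiber sequence
$\bC\to R\Gamma(\fY,\mathcal O)\to\bC[-n]$.
The natural map $R\Gamma(-,\mathcal O)=\operatorname{End}(\mathcal O)\to HH$
is the identity on a point,
so that it induces the identity on the third terms.
Hence $\tau$ is an isomorphism on $H^n(\fY,\mathcal O)$.
\end{proof}

By Beilinson's resolution of the diagonal, which is $T$-equivariant,
$\Perf\fP$ has a full exceptional collection consisting of
the bundles $\Omega^j(j)$, $0\le j\le n+1$, with all their $T$-linearizations.
Let $\mathcal S$ be the set of their restrictions to $\fY$.
It split-generates $\Perf\fY$ and contains $\mathcal O_\fY$.

\begin{corollary}\label{cr:kernel}
The kernel of $\partial:K_0(\Perf\fY)\to K_n(\bC)$
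is spanned by the classes of the objects of $\mathcal S$.
\end{corollary}

\section{Fukaya categories of immersed branes}\label{sc:fuk}

Let $X=\{x_1^m+\dots+x_m^m=0\}$, $D_i=X\cap\{x_i=0\}$,
$D=\bigcup_iD_i$ and $M=X\setminus D$.
The group $H=\pi_1(M)$ is the fundamental group of the ambient torus.
It is the abelian group generated by the meridians $h_1,\dots,h_m$
with the relation $h_1\cdots h_m=1$.
We write $\Mt$ for the universal cover of $M$.

A \emph{brane} is a connected closed exact Lagrangian submanifold
$L\subset\Mt$ with a grading, a spin structure,
and a local system of finite-dimensional complex vector spaces.
Branes are the objects of the exact Fukaya category $\cF_0$ of $\Mt$.
For a $\bC$-algebra $B$, we define $\cF_B$ in the same way,
using local systems of finitely generated free right $B$-modules
and $B$-linear maps between their fibers.

The relative Fukaya category $\cF(X,D)$ of \cite{ShCY} (see also \cite{PS})
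is a curved $H$-graded $A_\infty$-category over $R$,
in which a disk meeting $D_i$ with multiplicity $u_i$
has weight $r^u=\prod_ir_i^{u_i}$.
We take branes as objects and keep the morphisms of $H$-degree zero:
\[
 \hom(L,L')=\prod_{u\in\bZ_{\ge0}^m}r^u\cdot CF(L,h^uL').
\]
Here $CF$ is the Floer complex in $\Mt$.
This is a free $\CQ$-module of finite rank,
filtered by the \emph{order} $u_1+\dots+u_m$.
The part of order zero, which we call the \emph{reduction}, is $\cF_0$.

Our class of objects is larger than in \cite{ShCY,PS} in two ways,
neither of which changes the analysis.
Local systems only weight each curve by parallel transport along its boundary,
so that the results of \cite{SePL} quoted below hold for $\cF_B$
with the same proofs.
Secondly, the image of $L$ in $M$ may be immersed.
In the construction by Hamiltonian perturbations,
embeddedness serves to exclude disk bubbles contained in $M$.
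Such a disk lifts to $\Mt$, where $L$ is embedded and exact,
and is therefore constant.
Sheridan treats his immersed sphere in the same way \cite{ShP,ShCY}.

An \emph{immersed brane} is a pair $(E,b)$ of a finite direct sum
$E=L_1\oplus\dots\oplus L_k$ of branes and a solution $b\in\hom^1(E,E)$ of
\[
 \sum_{j\ge0}\mu^j(b,\dots,b)=0
\]
whose reduction is strictly lower triangular.
The triangularity makes the sum converge.
If one sets $r_i=q$ and rescales $L_j$ by $q^{j\epsilon}$ for a small $\epsilon$
of the appropriate sign, then $b$ has positive valuation.
So $b$ is a bounding cochain on the immersion $\bigsqcup_jL_j\to X$,
as in \cite{AJ}.
Immersed branes form an uncurved $A_\infty$-category $\Fim(X,D)$ over $\CQ$,
and we set
\[
 \Fim(X)=\Fim(X,D)\otimes_{\CQ}\bK .
\]
The reduction of an immersed brane is a twisted complex over $\cF_0$.
The cone of a closed morphism between immersed branes is an immersed brane,
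so that $H^0\Fim(X,D)$ is triangulated.

Cohomological units exist automatically.
Suppose that the endomorphism complex, truncated at some order,
has a cohomological unit $e$.
The obstruction $o$ to lifting $e$ to the next order
is the value of a derivation,
so that $e^2=e$ gives $o=2o$ and $o=0$.
A lift acts invertibly on cohomology, hence there is a unit at the next order.
The truncations are finite-dimensional, and one can pass to the limit.

The space $\Mt$ is also the universal cover
of the $n$-dimensional pair of pants.
By a \emph{sphere}, we mean a lift to $\Mt$
of Sheridan's immersed Lagrangian sphere \cite{ShP}, with any grading.
The spheres are indexed up to shift by $\bZ^m/\bZ\mathbf1$,
and project to $m^{m-1}$ embedded spheres in $M$.
Let $\cA_0\subset\cF_0$ be the full subcategory of spheres.
We use the following results.

\begin{theorem}\label{th:known}
\begin{enumerate}
\item[(1)] \emph{(\cite{ShP}, \cite[Section 2 and Proposition 3.2]{NU})}
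The split closure of $\cA_0$ is quasi-equivalent to $\Perf\fY$,
and the spheres correspond to the shifts of the objects of $\mathcal S$.
The spheres with indices $a$ and $a+e_i$ have non-zero Floer cohomology.
\item[(2)] \emph{(\cite[Propositions 3.1 and 3.4]{NU})}
The vanishing cycles of the pencil spanned by $X$ and $\{x_1\cdots x_m=0\}$
lift to objects isomorphic to spheres.
There are arbitrarily small neighborhoods $W\subset X$ of the singular locus
of $D$ such that a product of Dehn twists along the vanishing cycles is isotopic,
through graded symplectic automorphisms of $(X,D)$,
to an automorphism $\phi$ with $\phi(W)=W$ which is negative outside $W$.
The latter means that some power of $\phi$
strictly decreases the phase of every Lagrangian subspace there.
\item[(3)] \emph{(\cite[Section 1.2]{ShCY}, see also \cite{GHHPS1})}
For suitable units $\psi_i$, there is a filtered $\CQ$-linear $A_\infty$-functor
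from the spheres in $\cF(X,D)$, with suitable bounding cochains, to $\MF(S,w)$.
It takes the spheres onto the objects $R(a)$ up to shift,
and is a quasi-isomorphism on the associated graded morphism complexes.
\end{enumerate}
\end{theorem}

The next lemma is Seidel's argument \cite[Lemma 9.2]{SeK3} with coefficients.

\begin{lemma}\label{lm:generation}
The spheres, with the trivial local system $B$, split-generate $\cF_B$.
\end{lemma}

\begin{proof}
Let $E$ be an object supported on $L$.
Only finitely many translates of $L$ meet $L$,
so that $L$ embeds in a finite cover $M'$ of $M$.
Choose $W$ disjoint from the image of $L$.
The isotopy in Theorem \ref{th:known}(2) is Hamiltonian
since $X$ is simply connected, and it lifts to $M'$.
Each Dehn twist lifts to a product of twists along disjoint spheres.
The exact triangle for Dehn twists \cite[Corollary 17.17]{SePL}
gives a morphism $E\to\phi^d(E)$ in $M'$,
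whose cone is a twisted complex of spheres.
The phase of $\phi^d(L)$ tends uniformly to $-\infty$,
so that $CF^0(E,\phi^d(E))=0$ for large $d$.
The morphism is then zero, and $E$ is a summand of a shift of the cone.

By \cite[Lemma 1.4]{Ab}, split-generation of $E$ amounts to the unit
lying in the image of the composition map
$CF(-,E)\otimes CF(E,-)\to CF(E,E)$ on cohomology,
where the derived tensor product is over the spheres.
This map is graded by $\pi_1(M')$,
and its part of degree zero is the corresponding map for $\Mt$.
\end{proof}

In particular, $D^b\cF_0$ is a dense subcategory of $\Perf\fY$;
every object of the latter is a summand of an object of the former.
Thomason's theorem \cite[Theorem 2.1]{Th} says that
a dense triangulated subcategory consists of the objects
whose classes lie in the image of its Grothendieck group.
In Section \ref{sc:K}, we use it to prove the following:

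\begin{proposition}\label{pr:limit}
One has $D^b\cF_0\cong\Perf\fY$.
For $n=3$, this category is generated under shifts and cones
by the spheres and the local systems on one Lagrangian diffeomorphic to $N$.
\end{proposition}

We pass from $\cF_0$ to $\Fim(X,D)$ by the following lemma.

\begin{lemma}\label{lm:lift}
Let $P$ be an immersed brane with reduction $P_0$,
let $E_0$ be a twisted complex over $\cF_0$,
and let $e_0:E_0\to P_0$ be a closed morphism of degree zero.
Assume that composition with $he_0$ gives a bijection
\[
 HF^i(E_0,hE_0)\to HF^i(E_0,hP_0)
\]
for $i=1,2$ and all $h\in H$.
Then there is an immersed brane $E$ with reduction $E_0$
and a closed morphism $E\to P$ with reduction $e_0$.
\end{lemma}

\begin{proof}
Let $b_P$ be the bounding cochain of $P$.
For lifts $b$ of the differential of $E_0$ and $e$ of $e_0$, put
\[
 \omega=\sum\mu(b,\dots,b),\qquad
 \theta=\sum\mu(b_P,\dots,b_P,e,b,\dots,b).
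\]
Suppose that both have order at least $j$, which is true for $j=1$.
The $A_\infty$-relations and the equation for $b_P$ show that
their parts $\omega_j$, $\theta_j$ of order $j$ satisfy
\[
 \mu^1(\omega_j)=0,\qquad \mu^1(\theta_j)\pm\mu^2(e_0,\omega_j)=0,
\]
where the operations are those of twisted complexes over $\cF_0$.
So $(\omega_j,\theta_j)$ is a cocycle
in the mapping cone of composition with $e_0$.
By assumption it is a coboundary.
Changing $(b,e)$ by a term of order $j$
changes $(\omega_j,\theta_j)$ by the coboundary of that term,
so that we can make it vanish.
The process converges to a solution of $\omega=\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\cT=H^0\Fim(X,D)$ and let $\cT^\pi$ be its idempotent completion.
By Proposition \ref{pr:limit},
reduction extends to an exact functor $\cT^\pi\to D^b\cF_0$.
This functor detects isomorphisms.
Indeed, if $C\in\cT^\pi$ has zero reduction,
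then so does $C\oplus C[1]$, which lies in $\cT$ by Thomason's theorem.
All graded pieces of its endomorphism complex are acyclic,
and completeness gives $C=0$.

We first show that $\cT=\cT^\pi$.
Let $C\in\cT^\pi$, and choose a twisted complex $E_0$
isomorphic to its reduction.
The object $P=C\oplus C[2j+1]$ has class zero, and hence lies in $\cT$.
Since $\bigoplus_hHF^*(E_0,hE_0)$ is finite-dimensional,
the inclusion $E_0\to P_0$ of the first summand
satisfies the assumption of Lemma \ref{lm:lift} for large $j$.
We obtain an immersed brane $E$ and a morphism $E\to P\to C$
which reduces to an isomorphism, so that $C\cong E$.
For $n=3$, we may build $E_0$ from the spheres and $N$,
which proves the second statement of the theorem.

Let $\cT'\subset\cT$ consist of the immersed branes built from spheres.
For $E\in\cT$, the reduction of $E\oplus E[1]$ is isomorphic
to a twisted complex of spheres,
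by Lemma \ref{lm:generation} and Thomason's theorem.
Lemma \ref{lm:lift} then shows that $E\oplus E[1]$
is isomorphic to an object of $\cT'$.
Hence $\cT$ is the idempotent completion of $\cT'$.

The functor in Theorem \ref{th:known}(3) takes a bounding cochain
on a sum of spheres to a Maurer-Cartan element on a sum of shifts of the $R(a)$.
The series defining it converges,
because the graded pieces of $S$ are complete.
Adding this element to the differential gives a matrix factorization.
We obtain an exact functor $\cT'\to\HMF(S,w)$.
Filtering morphism complexes by the order,
and then by the triangular structure, shows that it is full and faithful.
Its image contains all $R(a)$, so that Lemma \ref{lm:mf} gives
\[
 H^0\Fim(X,D)\cong\HMF(S,w)^\pi .
\]
Finally we invert $Q$.
The category $\HMF(S,w)\otimes\bK\cong D^b\coh Z_\psi$ is idempotent complete,
and it is dense in $\HMF(S,w)^\pi\otimes\bK\cong H^0\Fim(X)$.
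The two categories are therefore equivalent.
\end{proof}

\section{Real hypersurfaces as Lagrangians}\label{sc:real}

\begin{lemma}\label{lm:real}
Every connected closed smooth hypersurface $L\subset\bR^{n+1}$
is diffeomorphic to the Lagrangian underlying a brane.
\end{lemma}

\begin{proof}
Translate $L$ into the positive orthant,
and write it as the regular zero set of a smooth function.
Approximate this function in the $C^1$-norm near $L$
by a real polynomial $P$, whose degree $d$ we take to be a multiple of $m$.
After a perturbation, the projective closure of $\{P=0\}$
is transverse to all torus orbits of $\bP^{n+1}_\bC$.
The real locus of $M_P=\{P=0\}\cap(\bC^\times)^{n+1}$
then has a component $L_P$ in the positive orthant
which is diffeomorphic to $L$.

The Liouville form of $M_P$ is $-d^c$ of the function
$m\log\sum_i|x_i|^2-\sum_i\log|x_i|^2$ of the homogeneous coordinates.
Complex conjugation reverses this form, so that it vanishes on $L_P$.
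Hence $L_P$ is an exact Lagrangian.

The complex polynomials of degree $d$ satisfying the transversality condition
form a connected space, which contains the Fermat polynomial.
The Liouville completion of $M_P$ is therefore isomorphic to that of
the Fermat hypersurface $M_d\subset(\bC^\times)^{n+1}$ of degree $d$.
The map $x_i\mapsto x_i^{d/m}$ makes $M_d$ a finite unramified cover of $M$.
The Liouville completion of a smooth affine variety does not depend
on the choices of compactification and metric \cite[Section (4b)]{SeB},
so that we may use the structure pulled back from $M$.
The negative Liouville flow moves $L_P$ into $M_d$.

The group $\pi_1(M_P)$ is that of the ambient torus,
and the positive orthant is contractible.
Hence $L_P$ lifts to $\Mt$.
The residue volume form of $P$ is real on $L_P$,
so that the Maslov class vanishes for this form.
Since $\Mt$ is simply connected, it vanishes for every volume form on $\Mt$.
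Finally, $L$ is stably parallelizable, and hence spin.
\end{proof}

We write $\mathbf K$ for the K-theory spectrum of $\bC$.
A representation $\rho$ of rank $k$ of the fundamental group of a space $U$
defines a class $[\rho]\in\mathbf K^0(U)$.
We identify $K_n(\bC)$ with the reduced group $\widetilde{\mathbf K}^0(S^n)$.

\begin{lemma}\label{lm:represent}
For every $\alpha\in K_n(\bC)$, there exist
\begin{itemize}
\item a finite connected locally CAT(0) cube complex $U$
and a map $g:U\to S^n$,
\item a representation $\rho:\pi_1(U)\to GL_k(\bC)$
with $[\rho]-k=g^*\alpha$, and
\item a closed smooth hypersurface $L\subset\bR^{n+1}$, possibly disconnected,
and a map $f:L\to U$ such that $g\circ f$ has degree one.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi\to S^n$ be the homotopy pull-back of
$BGL(\bC)\to BGL(\bC)^+$ along $\alpha$, where $GL(\bC)$ is discrete.
This map has acyclic homotopy fibers, so that it is a homology isomorphism.
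Model $\Pi$ by a simplicial complex.
By Leary \cite[Theorem A]{Le},
there is a homology isomorphism $U_\infty\to\Pi$
from a locally CAT(0) cube complex,
which is a directed union of finite connected locally CAT(0) subcomplexes.

The suspension $\Sigma U_\infty\to S^{n+1}$ is a homology isomorphism
of simply connected spaces, and hence has a homotopy inverse.
The inverse takes values in $\Sigma U$
for one of the finite subcomplexes $U$.
Let $g$ be the map $U\to\Pi\to S^n$.
The map $U\to\Pi\to BGL(\bC)$ gives a representation $\rho$,
which has finite rank since $\pi_1(U)$ is finitely generated.
By construction $[\rho]-k=g^*\alpha$.

Let $t:S^{n+1}\to\Sigma U\to[-1,1]$ be the suspension coordinate.
Choose a smooth function $t'$ with $|t-t'|<1/2$
and with $0$ as a regular value, and put $L=\{t'=0\}$.
This hypersurface misses a point of $S^{n+1}$,
and it maps to $U\times(-1,1)$, which defines $f$.
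Its fundamental class is the Mayer-Vietoris boundary of $[S^{n+1}]$
for the cover by $\{t<1/2\}$ and $\{t>-1/2\}$.
Naturality of this boundary map shows that $g\circ f$ has degree one
for a suitable orientation.
\end{proof}

\section{Local systems and algebraic K-theory}\label{sc:K}

We regard branes as objects of $\Perf\fY$.
The trace $\tau$ of Lemma \ref{lm:boundary} then defines a linear map
$\tau:HF^n(E,E)\to\bC$ for every brane $E$,
with $\tau(xy)=(-1)^{|x||y|}\tau(yx)$.

We need two standard properties of exact Floer theory
\cite[Section (12e)]{SePL}.
First, the Floer complex between two local systems $\xi$, $\xi'$
on the same Lagrangian $L$ is homotopy equivalent to $C^*(L;\Hom(\xi,\xi'))$.
This equivalence is compatible with module structures on the coefficients,
and takes the unit to the identity.
Second, the maps
\[
 \int:HF^n(E,E)\cong H^n(L;\operatorname{End}\xi)\xrightarrow{\ \int_L\tr\ }\bC,
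 \qquad E=(L,\xi),
\]
are also graded symmetric, and the pairings $(x,y)\mapsto\int xy$ are perfect.
Here $L$ carries the orientation determined by its brane structure.

\begin{lemma}\label{lm:constant}
There is a constant $c\in\bC^\times$ such that $\tau=c\int$
for every brane with a semisimple local system.
\end{lemma}

\begin{proof}
By perfectness, there is a unique $\gamma_E\in HF^0(E,E)$
with $\tau(x)=\int\gamma_Ex$.
The symmetry of both traces gives $\gamma_{E'}x=x\gamma_E$
for all $x\in HF^*(E,E')$.
If the local system is irreducible, then $\gamma_E$ is a scalar,
and two such scalars agree whenever $HF^*(E,E')\ne0$.
By Theorem \ref{th:known}(1), all spheres have the same scalar $c$.
It is non-zero by the last statement of Lemma \ref{lm:boundary},
since $\mathcal O_\fY$ corresponds to a sphere.
By Lemma \ref{lm:generation}, every non-zero brane
has non-zero Floer cohomology with some sphere.
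This proves the lemma for irreducible local systems,
and the relation $\gamma_{E'}x=x\gamma_E$ extends it to their direct sums.
\end{proof}

\begin{proposition}\label{pr:class}
Let $\alpha$, $U$, $g$ and $\rho$ be as in Lemma \ref{lm:represent}.
Let $L$ be the Lagrangian underlying any brane,
$p:L'\to L$ be a connected finite cover,
and $f:L'\to U$ be any map.
Then $\nu=c\cdot\deg(g\circ f)$ is an integer, and
\[
 \partial[(L,p_*f^*\rho)]-k\,\partial[(L,p_*\bC)]=\pm\nu\,\alpha .
\]
\end{proposition}

\begin{proof}
Put $G=\pi_1(U)$ and $B=\bC[G]$, and let $\epsilon:B\to\bC$ be the augmentation.
Left multiplication defines a local system of right $B$-modules on $U$,
which we also denote by $B$.
By Lemma \ref{lm:generation}, the object $(L,p_*f^*B)$ of $\cF_B$
defines an object $\cE$ in the split closure of $\Perf\fY\otimes B$.
For a complex $V$ of left $B$-modules, put $\Phi(V)=\cE\otimes_BV$.
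If $V$ is a finite-dimensional representation,
then $\Phi(V)$ is the brane $(L,p_*f^*V)$.
Set
\[
 \kappa=\partial[\cE]\in K_n(B).
\]
By the naturality of $\partial$, the left hand side of the formula
is $\rho_*\kappa-k\,\epsilon_*\kappa$.

The group $G$ is a torsion-free CAT(0) group with classifying space $U$.
By Wegner's proof of the Farrell-Jones conjecture for such groups \cite{We},
the assembly map $\pi_n(U_+\wedge\mathbf K)\to K_n(B)$ is bijective.
Let $z$ be the inverse image of $\kappa$.
The composite of assembly with $\rho_*$
is the Kronecker pairing with $[\rho]$.
Therefore
\begin{equation}\label{eq:kronecker}
 \rho_*\kappa-k\,\epsilon_*\kappa
 =\langle g^*\alpha,z\rangle=\langle\alpha,g_*z\rangle=\pm\nu'\alpha ,
\end{equation}
where $\nu'\in\bZ$ is the second component of
\[
 g_*z\in\pi_n(S^n_+\wedge\mathbf K)=K_n(\bC)\oplus K_0(\bC).
\]
Let $\bar z\in H_n(U;\bZ)$ be the image of $z$
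under $\mathbf K\to H\bZ$,
and let $\eta\in H^n(U;\bC)=\operatorname{Ext}^n_B(\bC,\bC)$
be the pull-back of the generator of $H^n(S^n;\bZ)$.
Then $\nu'=\eta(\bar z)$, and it remains to show that $\nu'=\pm\nu$.

Let $\mathcal D$ be the derived dg category of complexes of left $B$-modules
with finite-dimensional cohomology.
The tensor product functor $\Perf B\otimes\mathcal D\to\Perf\bC$
induces a pairing
\[
 \langle\ ,\ \rangle:HH_n(B)\otimes HH_{-n}(\mathcal D)\to\bC .
\]
We view the endomorphism $\eta$ as a class in $HH_{-n}(\mathcal D)$.
If $\eta$ is represented by a bar cocycle,
then its pairing with a Hochschild chain $b_0[b_1|\cdots|b_n]$
is $\pm\epsilon(b_0)\,\eta(b_1,\dots,b_n)$.
In other words, it is the evaluation of $\eta$
on the image under $HH_n(B)\to H_n(G;\bC)$.
The Dennis trace commutes with assembly \cite{LR},
and $\mathbf K\to HH(\bC)=H\bC$ factors through $H\bZ$.
Hence the image of the Dennis trace $\ch(\kappa)$
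in $H_n(G;\bC)$ is $\bar z$, and
\begin{equation}\label{eq:dennis}
 \nu'=\pm\langle\ch(\kappa),\eta\rangle .
\end{equation}

The functor $\Phi:\mathcal D\to\Perf\fY$ is the composite
of the external product with $\cE$ and the tensor product over $B$.
On Hochschild homology, it is therefore the contraction with
\[
 \ch(\cE)\in HH_*(\Perf\fY)\otimes HH_*(B).
\]
By Lemma \ref{lm:boundary}, one has
$\ch(\kappa)=(\tau\otimes\mathrm{id})\ch(\cE)$.
It follows that
\begin{equation}\label{eq:contraction}
 \langle\ch(\kappa),\eta\rangle=\pm\tau(\Phi(\eta)),
\end{equation}
where $\Phi(\eta)\in HF^n(E,E)$ and $E=\Phi(\bC)=(L,p_*\bC)$.

To compute $\Phi(\eta)$, we use the first property of Floer theory above
for the complex of right $B$-modules $CF(E,(L,p_*f^*B))$.
Tensoring it with $V$ gives maps
\[
 \Hom(E,\Phi(V))\cong H^0\bigl(L;\Hom(p_*\bC,p_*f^*V)\bigr)
 \to H^0(L';f^*V),
\]
the second of which takes diagonal entries
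with respect to the sheets of $p$.
They are natural for $V$ in the derived category of $B$,
and for $V=\bC$ they send the identity to $1$.
Naturality for $\eta:\bC\to\bC[n]$ shows that
$\Phi(\eta)$ is sent to $f^*\eta$.
The local system $p_*\bC$ has finite monodromy, so that it is semisimple.
Lemma \ref{lm:constant} now gives
\[
 \tau(\Phi(\eta))=c\int_L\tr\Phi(\eta)=\pm c\int_{L'}f^*\eta
 =\pm c\cdot\deg(g\circ f).
\]
Together with \eqref{eq:kronecker}, \eqref{eq:dennis}
and \eqref{eq:contraction}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:limit}]
Let $\mathcal G\subset K_0(\Perf\fY)$ be the subgroup spanned by branes.
It contains the kernel of $\partial$ by Corollary \ref{cr:kernel}.
By Thomason's theorem, it suffices to show
that $\partial(\mathcal G)=K_n(\bC)$.

Take $\alpha\in K_n(\bC)$ and apply Lemma \ref{lm:represent}.
Let $L_j$ be the components of the resulting hypersurface
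and $d_j$ be the degrees of $L_j\to S^n$, so that $\sum_jd_j=1$.
Each $L_j$ underlies a brane by Lemma \ref{lm:real}.
Proposition \ref{pr:class} with $p=\mathrm{id}$ shows that
$cd_j\in\bZ$ and $cd_j\alpha\in\partial(\mathcal G)$.
Summing over $j$, we find that $c$ is an integer
and that $c\alpha\in\partial(\mathcal G)$.
The non-zero integer $c$ does not depend on $\alpha$,
and $K_n(\bC)$ is divisible by Suslin's theorem \cite{Su}.
Hence $\partial(\mathcal G)=K_n(\bC)$.

For $n=3$, realize $N$ as a Lagrangian by Lemma \ref{lm:real}.
Liu and Sun \cite[Theorem 1.1]{LS} proved that
a closed oriented hyperbolic 3-manifold has a finite cover
with a map of degree one to any given closed oriented 3-manifold.
Choose such covers $p_j:N_j\to N$ with maps $N_j\to L_j$.
Proposition \ref{pr:class}, applied to $p_j$ and $N_j\to L_j\to U$,
produces the same classes $cd_j\alpha$ from local systems on $N$.
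\end{proof}

We close by showing that local systems of higher rank
cannot be dropped from Proposition \ref{pr:limit}.

\begin{proposition}\label{pr:rank}
For $n=3$, the triangulated subcategory of $D^b\cF_0$
generated by branes with local systems of rank one is not split-closed.
\end{proposition}

\begin{proof}
This subcategory is dense, and $\partial$ is surjective.
So it suffices to show that the classes $\partial[(L,\chi)]$
with $\chi$ of rank one lie in a proper subgroup of $K_3(\bC)$.

Sheridan's computation of $\cA_0$ is valid over $\bZ$
\cite[Section 2.2]{GHHPS1},
and the characterization in \cite[Lemma 2.1]{NU} is valid over $\bQ$.
We may therefore choose the equivalence in Theorem \ref{th:known}(1) over $\bQ$.
Lemma \ref{lm:boundary} holds over $\bQ$ with the same proof,
and Lemma \ref{lm:generation} descends to $\bQ$
since the criterion at the end of its proof is linear.
The universal local system of rank one on $L$ thus gives a class
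$\kappa\in K_3(\bQ[H_1(L;\bZ)])$ with $\partial[(L,\chi)]=\chi_*\kappa$.
This group ring is a product of Laurent polynomial rings over cyclotomic fields.
By the fundamental theorem of K-theory,
$\chi_*\kappa$ lies in the subgroup $A\subset K_3(\bC)$
generated by $K_1(\bC)\cdot K_2(\bC)$ and the image of $K_3(\bQ^{\mathrm{ab}})$.

The Borel regulator $K_3(\bC)\to\bR$ vanishes on $K_1(\bC)\cdot K_2(\bC)$.
Its values on $A$ are therefore unchanged
by automorphisms of $\bC$ over $\bQ^{\mathrm{ab}}$.
By Borel's theorem \cite{Bo}, $K_3(\bQ(\sqrt[3]2))$ contains an element
whose regulator is non-zero at a complex embedding.
Its regulator at the real embedding is zero.
The two embeddings are conjugate over $\bQ^{\mathrm{ab}}$,
so that the image of this element in $K_3(\bC)$ does not lie in $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} M.~Abouzaid,
\emph{A geometric criterion for generating the Fukaya category},
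Publ. Math. IH\'ES 112 (2010).

\bibitem{AJ} M.~Akaho and D.~Joyce,
\emph{Immersed Lagrangian Floer theory},
J. Differential Geom. 86 (2010).

\bibitem{Bo} A.~Borel,
\emph{Stable real cohomology of arithmetic groups},
Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem{Fu} K.~Fukaya,
\emph{Unobstructed immersed Lagrangian correspondence
and filtered $A_\infty$ functor}, arXiv:1706.02131.

\bibitem{GHHPS1} S.~Ganatra, A.~Hanlon, J.~Hicks, D.~Pomerleano and N.~Sheridan,
\emph{Integrality of mirror maps and arithmetic homological mirror symmetry
for Greene-Plesser mirrors}, arXiv:2312.01949.

\bibitem{GHHPS2} S.~Ganatra, A.~Hanlon, J.~Hicks, D.~Pomerleano and N.~Sheridan,
\emph{Homological mirror symmetry for Batyrev mirror pairs}, arXiv:2406.05272.

\bibitem{GGK} M.~Green, P.~Griffiths and M.~Kerr,
\emph{N\'eron models and limits of Abel-Jacobi mappings},
Compos. Math. 146 (2010).

\bibitem{Ha} S.~Haney,
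\emph{Open enumerative mirror symmetry for lines in the mirror quintic},
preprint (2024).

\bibitem{Haug} L.~Haug,
\emph{The Lagrangian cobordism group of $T^2$}, Selecta Math. 21 (2015).

\bibitem{HV} J.-C.~Hausmann and P.~Vogel,
\emph{The plus construction and lifting maps from high dimensional manifolds},
Proc. Sympos. Pure Math. 32 (1978).

\bibitem{HK} M.~Hoyois and A.~Krishna,
\emph{Vanishing theorems for the negative K-theory of stacks},
Ann. K-Theory 4 (2019).

\bibitem{JW} R.~Jefferson and J.~Walcher,
\emph{Monodromy of inhomogeneous Picard-Fuchs equations},
Commun. Number Theory Phys. 8 (2014).

\bibitem{Jo} D.~Joyce,
\emph{Conjectures on Bridgeland stability for Fukaya categories of
Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow},
arXiv:1401.4949.

\bibitem{Ko} M.~Kontsevich,
\emph{Homological algebra of mirror symmetry}, Proc. ICM Z\"urich (1994).

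\bibitem{Le} I.~Leary,
\emph{A metric Kan-Thurston theorem}, J. Topol. 6 (2013).

\bibitem{Li} Y.~Li,
\emph{Thomas-Yau conjecture and holomorphic curves}, arXiv:2203.01467.

\bibitem{LS} Y.~Liu and H.~Sun,
\emph{Virtual 1-domination of 3-manifolds}, Compos. Math. 154 (2018).

\bibitem{LR} W.~L\"uck and H.~Reich,
\emph{Detecting K-theory by cyclic homology},
Proc. London Math. Soc. 93 (2006).

\bibitem{NU} Y.~Nohara and K.~Ueda,
\emph{Homological mirror symmetry for the quintic 3-fold},
Geom. Topol. 16 (2012).

\bibitem{Or} D.~Orlov,
\emph{Derived categories of coherent sheaves and triangulated categories
of singularities}, Progr. Math. 270 (2009).

\bibitem{PS} T.~Perutz and N.~Sheridan,
\emph{Constructing the relative Fukaya category}, arXiv:2203.15482.

\bibitem{Ru} D.~Ruberman,
\emph{Seifert surfaces of knots in $S^4$}, Pacific J. Math. 145 (1990).

\bibitem{SeICM} P.~Seidel,
\emph{Fukaya categories and deformations}, Proc. ICM Beijing (2002).

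\bibitem{SeB} P.~Seidel,
\emph{A biased view of symplectic cohomology},
Current Developments in Mathematics 2006.

\bibitem{SePL} P.~Seidel,
\emph{Fukaya categories and Picard-Lefschetz theory}, EMS (2008).

\bibitem{SeK3} P.~Seidel,
\emph{Homological mirror symmetry for the quartic surface},
Mem. Amer. Math. Soc. 236 (2015).

\bibitem{ShP} N.~Sheridan,
\emph{On the homological mirror symmetry conjecture for pairs of pants},
J. Differential Geom. 89 (2011).

\bibitem{ShCY} N.~Sheridan,
\emph{Homological mirror symmetry for Calabi-Yau hypersurfaces
in projective space}, Invent. Math. 199 (2015).

\bibitem{SS} N.~Sheridan and I.~Smith,
\emph{Homological mirror symmetry for generalized Greene-Plesser mirrors},
Invent. Math. 224 (2021).

\bibitem{Su} A.~Suslin,
\emph{On the K-theory of local fields}, J. Pure Appl. Algebra 34 (1984).

\bibitem{Th} R.~Thomason,
\emph{The classification of triangulated subcategories},
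Compos. Math. 105 (1997).

\bibitem{We} C.~Wegner,
\emph{The K-theoretic Farrell-Jones conjecture for CAT(0)-groups},
Proc. Amer. Math. Soc. 140 (2012).

\end{thebibliography}

\end{document}
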